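\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GOSSIP}{\ensuremath{\mathcal{GOSSIP}}}
\newcommand{\GF}{\ensuremath{\mathcal{GOSSIP}_f}}
\newcommand{\LOCAL}{\ensuremath{\mathcal{LOCAL}}}
\newcommand{\Rumor}{\textsc{Rumor}}
\newcommand{\PPUSH}{\texttt{PPUSH}}
\newcommand{\polylog}{\mathrm{polylog}}

\begin{document}

\title{Global Computation with Busy Signals:\\ Tight Bounds for Rumor Spreading with Bounded Fan-In}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast information can spread in an unknown network whose nodes can answer only a limited number of calls. In the \GOSSIP{} model each node calls one neighbor per round, and $O(D+\polylog\,n)$ rounds are known to suffice on every graph of diameter $D$. That model lets a node answer any number of calls at once. Once this number is capped at $f$, the diameter is out of reach. A natural benchmark is then the optimal broadcast time $b$ of a scheduler who knows the graph and puts each node in at most one call per round.

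We prove that for every $f$ and every $b\ge 2\log n$, the worst-case number of rounds on $n$-node graphs of broadcast time at most $b$ is
\[
\exp\Big(\Theta\big(\log b+\sqrt{\log(n/f)\cdot\log b}\,\big)\Big).
\]
In particular, graphs of polylogarithmic broadcast time can be handled in polylogarithmic time if and only if $f\ge n/\polylog\,n$. On the other hand, even $f=1$ allows $n^{o(1)}$ rounds whenever $b=n^{o(1)}$, with no assumption on conductance or expansion.

Our analysis also shows that pushing the rumor to a random uninformed neighbor takes $\exp((1+o(1))\sqrt{2\ln n\ln b})$ rounds in the worst case, for $(\log n)^{\omega(1)}\le b\le n^{o(1)}$. No push algorithm has a smaller constant in the exponent.
\end{abstract}

\maketitle

\section{Introduction}

A basic task in a network is the \Rumor{} problem: every node starts with a message and must learn all the others. In the \LOCAL{} model, where a node talks to all of its neighbors in each round, this takes as many rounds as the diameter $D$. In the \GOSSIP{} model a node may call only one neighbor per round. Censor-Hillel, Haeupler, Kelner and Maymounkov~\cite{CHKM} proved that this restriction costs almost nothing. Nodes that know only the identifiers of their neighbors can finish in $O(D+\polylog\,n)$ rounds on every graph.

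The \GOSSIP{} model limits the calls that a node places, but not the calls that it answers. A single node may hold $n-1$ conversations in one round. Daum, Kuhn and Maus~\cite{DKM} and Ghaffari and Newport~\cite{GN} pointed out that real devices cannot do this, and showed that standard protocols can become polynomially slow when a node answers one call at a time. We write \GF{} for the model in which a node answers at most $f$ calls per round, and call $f$ the \emph{fan-in}.

With bounded fan-in no algorithm can match the diameter, as a star shows. The meaningful question is whether a distributed algorithm can keep up with a scheduler who knows the graph. Let $b(G)$ be the classical \emph{broadcast time} of $G$: the number of rounds that such a scheduler needs to inform all nodes from the worst source, when the calls of each round form a matching. Are $b(G)\cdot\polylog\,n$ rounds enough in an unknown graph? If not, how many are needed, and how much fan-in does the phenomenon of~\cite{CHKM} require?

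\subsection{Our results}
We answer these questions up to a constant factor in the exponent, for all values of the parameters.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large, $1\le f\le n$ and $2\log n\le b\le n$. The randomized round complexity of \Rumor{} in the \GF{} model, on $n$-node graphs with $b(G)\le b$, is
\[
\exp\Big(\Theta\big(\log b+\sqrt{\log(n/f)\cdot\log b}\,\big)\Big).
\]
The upper bound holds with high probability, even if an adversary decides which calls an overloaded node answers. The lower bound holds for spreading a single rumor with probability $1/4$. It holds even if the answered calls are chosen at random, the nodes share randomness, and they know the graph up to the assignment of identifiers.
\end{theorem}

Messages have unbounded size in both bounds, as in~\cite{CHKM}. The first consequence is that the equivalence of \GOSSIP{} and \LOCAL{} needs nearly linear fan-in, even on graphs where a scheduler needs fan-in one.

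\begin{corollary}\label{cor:polylog}
Graphs of polylogarithmic broadcast time admit a polylogarithmic-time \GF{} algorithm if and only if $f\ge n/\polylog\,n$. For fixed $\epsilon>0$ and $f\le n^{1-\epsilon}$, there are graphs of diameter $2$ with $b(G)\le2\log n$ on which every algorithm needs $\exp(\Omega(\sqrt{\log n\log\log n}))$ rounds.
\end{corollary}

The second consequence is positive. With $f=1$, every graph with $b(G)=n^{o(1)}$ is solved in $n^{o(1)}$ rounds, however poor its expansion.

Our algorithms build on the protocol \PPUSH{} of~\cite{GN}. In each round of \PPUSH, every informed node calls a uniformly random uninformed neighbor, if it has one. This presumes that nodes can see which neighbors are informed. More generally, in a \emph{push algorithm} only informed nodes place calls, and we allow them to pool all of their knowledge for free. For this class we obtain the exact constant in the exponent.

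\begin{theorem}\label{thm:ppush}
Let $\lambda=100\,b\lceil\log n\rceil$.
\begin{itemize}
\item[(i)] On every graph with $b(G)\le b$, \PPUSH{} informs all nodes within $b\lambda^2\exp(\sqrt{2\ln n\ln\lambda})$ rounds with high probability.
\item[(ii)] If $(\log n)^{\omega(1)}\le b\le n^{o(1)}$, then every push algorithm needs $\exp((1-o(1))\sqrt{2\ln n\ln b})$ rounds on some graph with $b(G)\le b$. In this range the bound in (i) is $\exp((1+o(1))\sqrt{2\ln n\ln b})$.
\end{itemize}
\end{theorem}

\subsection{Our Techniques}
Both bounds come from one recursion. A node that stays busy for a long time must be kept busy by many nodes that stay busy for almost as long.

For the upper bound, fix an optimal broadcast tree, which the algorithm does not know. Call a node heavy if it still has an uninformed neighbor $x$ rounds after being informed. Deleting the heavy nodes splits the tree into few pieces, and each piece is informed within $O(bx)$ rounds of being touched. A node that stays busy for $\lambda x$ rounds must therefore keep calling into untouched pieces. Random calls use up untouched pieces quickly, so the number of heavy nodes falls by a factor of $x$ when the threshold rises from $x$ to $\lambda x$. After $k$ such increases it has fallen by $\lambda^{k(k-1)/2}$. This quadratic exponent is the source of the square root.

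To use fan-in $f$, we start from about $f$ seeds. We run the recursion only until at most $f$ nodes are unfinished, at which point no overload is possible and a \GOSSIP{} algorithm completes the job.

For the lower bound, we hide each edge of a path among decoy edges. The decoys can be recognized only after crossing a smaller copy of the same construction. A scheduler who knows the path pays for the levels of this recursion additively, while an exploring algorithm pays multiplicatively. This would not stop uninformed nodes from exploring in advance. To stop them, we join every node to a common set of hubs. An uninformed node cannot tell the hubs from its other neighbors, so it calls hubs, and they are almost always busy.

\subsection{Related Work}
With unbounded fan-in, uniform gossip takes $O(\phi^{-1}\log n)$ rounds on graphs of conductance $\phi$~\cite{Gia}. The dependence on $\phi$ was weakened in~\cite{CS} and removed in~\cite{CHKM}. Haeupler~\cite{Hae} then gave a deterministic algorithm. We use his result as a black box, and we take from~\cite{CHKM} the idea of replaying calls in reverse. Dufoulon, Moses and Pandurangan~\cite{DMP} study small messages, again with unbounded fan-in, and achieve $\tilde O(D+\sqrt n)$ rounds.

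The closest earlier papers are~\cite{DKM,GN}. Daum, Kuhn and Maus introduced the random and adversarial answering rules that we use. They bound the slowdown of the pull protocol in terms of the ratio of maximum to minimum degree. Ghaffari and Newport proved that $b(G)=O(\alpha^{-1}\log n)$ on graphs of vertex expansion $\alpha$, and that \PPUSH{} takes $\alpha^{-1}\polylog\,n$ rounds. These guarantees can be polynomial in $n$ when $b(G)$ is logarithmic. The lower bounds in these papers either concern particular protocols or apply to the scheduler as well. We know of no earlier superpolylogarithmic separation between the scheduler and all distributed algorithms in this model. Dinitz, Halld\'orsson, Newport and Weaver~\cite{DHNW} obtain near-optimal all-to-all gossip in a different setting, where nodes can advertise to all neighbors and limited bandwidth forces $\Omega(n)$ rounds.

Approximating $b(G)$ centrally is a classical problem~\cite{Ravi,EK}, and its connection to spanning trees of small depth and degree is due to Ravi~\cite{Ravi}. Our counting argument uses the greedy spanner of~\cite{ADDJS}. It also uses the familiar principle that a sparse certificate for a random sample accounts for most of the population, as in~\cite{KKT}.

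\section{Preliminaries and Definitions}

\subsection{The \GF{} Model}
The network is a connected graph $G=(V,E)$ on $n$ nodes with distinct identifiers. A node knows its own identifier, those of its neighbors, and the parameters $n,f,b$. Rounds are synchronous, and in each round a node may call one neighbor. A node that receives at most $f$ calls answers them all. Otherwise it answers $f$ of them, chosen adversarially in our upper bounds and uniformly at random in our lower bound.

In an answered call, the two nodes exchange arbitrary messages computed from what they knew at the start of the round. If a call is not answered, the caller learns that it failed and the callee learns nothing about it.

We write $\log$ for $\log_2$ and set $L=\lceil\log n\rceil$. High probability means probability $1-O(1/n)$.

\subsection{Broadcast Trees and Replay}
In an optimal schedule the number of informed nodes at most doubles per round, and each node takes part in at most one call per round. This gives the only property of $b(G)$ that our algorithms use.

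\begin{lemma}\label{lem:tree}
If $b(G)\le b$, then $b\ge L$, and for every root $G$ has a spanning tree of depth at most $b$ and maximum degree at most $b$.
\end{lemma}

To \emph{replay} a round is to repeat its answered calls and no others. Replayed calls never fail. The next lemma is a form of the Reversal Lemma of~\cite{CHKM}.

\begin{lemma}[Replay Lemma]\label{lem:replay}
Suppose a set $C$ grew from one node, and each new member joined by answering a call from a member that had joined in an earlier round. Replaying these rounds backward and then forward gives every member of $C$ the knowledge of all members.
\end{lemma}
\begin{proof}
The joining calls form a tree, and their times increase along every path from the root. The backward replay carries everything to the root, and the forward replay distributes it.
\end{proof}

\section{Solving \Rumor{} in $\exp(O(\sqrt{\log n\log b}))$ Rounds}\label{sec:small}

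We first analyze an abstract process that covers both \PPUSH{} and the algorithm of Section~\ref{sec:large}. We then implement \PPUSH{} with fan-in one. Throughout, $b\ge b(G)$ and $\lambda=100\,bL$.

\subsection{Exploration Processes}

\begin{definition}\label{def:proc}
An \emph{exploration process} with levels $0,\dots,k$ maintains sets of \emph{awake} nodes $\emptyset\ne S_0\subseteq S_1\subseteq\cdots$ and distances $\delta_0\ge\delta_1\ge\cdots$ on pairs of nodes. Each $\delta_i$ is a pseudometric on $S_i$, possibly with infinite values, and is infinite if either argument is outside $S_i$. For $v\in S_i$ let
\[
U_i^j(v)=\{u:\ \{u,v\}\in E,\ \delta_i(v,u)>\lambda^j\}.
\]
In step $i\ge1$, each $v\in S_{i-1}$ \emph{picks} a uniformly random element of $U_{i-1}^j(v)$, for each level $j$ at which this set is nonempty. For each level, the picks of different nodes are independent given the past. The set $S_i$ consists of $S_{i-1}$ and all picked nodes, and $\delta_i(v,u)\le1$ whenever $v$ picked $u$. Otherwise $\delta_i$ may depend arbitrarily on the history.
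\end{definition}

\PPUSH{} is the special case in which $S_0$ is the source, $\delta_i=0$ on $S_i$, and one pick serves for all levels.

Let $a(v)$ be the first $i$ with $v\in S_i$. The \emph{lifetime} $\ell_j(v)$ is the least $\ell\ge0$ with $U^j_{a(v)+\ell}(v)=\emptyset$. The sets $U_i^j(v)$ shrink with $i$, and each pick removes an element. Hence lifetimes are less than $n$, and no pick is made after step $n^2$. The \emph{heavy} nodes of level $j$ are
\[
A_j=\{v:\ell_j(v)>\lambda^j\}.
\]

\begin{theorem}\label{thm:decay}
In every exploration process, $|A_k|\le n\,\lambda^{-k(k-1)/2}$ with probability at least $1-2kn^{-4}$.
\end{theorem}

Since $|A_0|\le n$, it suffices to fix $j<k$ and show that
\begin{equation}\label{eq:step}
|A_{j+1}|\le |A_j|/\lambda^j
\end{equation}
with probability at least $1-2n^{-4}$. In the rest of this subsection, a pick means a pick of level $j+1$, and $U_i(v)$ means $U_i^{j+1}(v)$.

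Fix a spanning tree $T^*$ as in Lemma~\ref{lem:tree}. Its diameter is at most $2b$. For $A\subseteq V$, the \emph{pieces} of $A$ are the singletons of $A$ and the components of $T^*-A$. There are at most $1+b|A|$ of them.

We summarize the picks by a sparse graph whose vertices are the pieces of $A_j$. Scan the picks in chronological order, ordering those of one step arbitrarily. Keep a pick $(v,u)$ as an edge if the pieces of $v$ and $u$ are at distance more than $2L$ in the graph kept so far. Let $Q_i$ be the graph kept through step $i$. Let $F_i$ be the set of pairs $(v,u)$ whose pieces are at distance more than $2L$ in $Q_i$. By construction, no pick of step $i$ lies in $F_i$.

For $v\in S_{i-1}$ with $U_{i-1}(v)\ne\emptyset$, define
\[
\pi_i(v)=\frac{|\{u\in U_{i-1}(v):(v,u)\in F_i\}|}{|U_{i-1}(v)|},
\]
and let $\pi_i(v)=0$ otherwise. Put $w=2b\lambda^j$. We prove three claims.
\begin{itemize}
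\item[(a)] If $v\in S_{i-1}$ and $u\in U_{i+w}(v)$, then $(v,u)\in F_i$.
\item[(b)] Every $v\in A_{j+1}$ has $\sum_i\pi_i(v)\ge\lambda^{j+1}/4$.
\item[(c)] With probability at least $1-2n^{-4}$, we have $\sum_{i,v}\pi_i(v)\le25\,b\,|A_j|\ln n$.
\end{itemize}
Since $25\,b\ln n\le\lambda/4$, Claims (b) and (c) give~\eqref{eq:step}.

\begin{proof}[Proof of Claim (a)]
We first show that a piece $P$ containing a node $y\in S_i$ lies in $S_{i+w}$ and has $\delta_{i+w}$-diameter at most $w$. This is clear for singletons. Otherwise $P$ is a subtree with no node of $A_j$. So within $\lambda^j$ steps of the waking of any $z\in P$, all neighbors of $z$ are awake and within distance $\lambda^j$ of $z$. By induction, a node of $P$ at tree distance $r$ from $y$ is awake by step $i+r\lambda^j$. Each tree edge of $P$ has an endpoint with $r\le2b-1$, so by step $i+w$ its endpoints are within distance $\lambda^j$. The diameter of $P$ is then at most $2b\lambda^j=w$.

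Now suppose $(v,u)\notin F_i$. The pieces of $v$ and $u$ are joined in $Q_i$ by a path of at most $2L$ edges. Every piece on it meets $S_i$, because it contains $v$ or an endpoint of a pick made by step $i$. Therefore
\[
\delta_{i+w}(v,u)\le(2L+1)w+2L\le\lambda^{j+1},
\]
and $u\notin U_{i+w}(v)$.
\end{proof}

\begin{proof}[Proof of Claim (b)]
Let $\ell=\ell_{j+1}(v)>\lambda^{j+1}$ and $m_i=|U_i(v)|$. Consider the $\ell-w-1$ steps $i$ with $a(v)<i<a(v)+\ell-w$. For each of them $m_{i+w}\ge1$, and Claim (a) gives $\pi_i(v)\ge m_{i+w}/m_{i-1}$.

Within one residue class of $i$ modulo $w+1$, these ratios telescope to a product of at least $1/n$. Each is at most $1$, so at most $L$ of them are below $1/2$. Hence
\[
\sum_i\pi_i(v)\ge\tfrac12\big(\ell-(w+1)(L+1)\big).
\]
Finally, $(w+1)(L+1)\le6bL\lambda^j\le\lambda^{j+1}/2$.
\end{proof}

\begin{proof}[Proof of Claim (c)]
The sets $F_i$ depend on the future of the process, so we use a union bound. First fix deterministic sets $F_1,F_2,\dots$ of pairs, and define $\pi_i$ from them as above. Then $\pi_i(v)$ is determined before step $i$, and it is the probability that $v$ makes a pick in $F_i$ at that step. Let
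\[
X_i=\mathbf 1[\text{no pick of a step $i'\le i$ lies in $F_{i'}$}]\cdot\exp\Big(\sum_{i'\le i}\sum_v\pi_{i'}(v)\Big).
\]
The picks of a step are independent and $(1-p)e^p\le1$, so $X_i$ is a supermartingale with $X_0=1$. By Markov's inequality, for every $y$,
\begin{equation}\label{eq:mart}
\Pr\Big[\text{no pick of any step $i$ lies in $F_i$, and }\sum_{i,v}\pi_i(v)\ge y\Big]\le e^{-y}.
\end{equation}

If $A_j=\emptyset$, there is one piece and all the actual sets $F_i$ are empty, so the claim is trivial. Suppose $|A_j|=q\ge1$, so that there are at most $2bq$ pieces. The kept graph has no cycle of length at most $2L$, so it has at most $4bq$ edges (Lemma~\ref{lem:girth}). The actual sets $F_i$ are determined by $A_j$ and the list of kept picks with their step numbers. The number of possibilities is at most $n^q(n^4+1)^{4bq}\le n^{21bq}$.

Apply~\eqref{eq:mart} to each possibility with $y=25\,bq\ln n$. The actual picks avoid the actual sets $F_i$. Hence the claim fails with probability at most $\sum_{q\ge1}n^{-4bq}\le2n^{-4}$.
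\end{proof}

This proves Theorem~\ref{thm:decay}.

\begin{proof}[Proof of Theorem~\ref{thm:ppush}(i)]
Let $k$ be the least integer with $\lambda^{k(k-1)/2}>n$, so $k\le2+\sqrt{2\ln n/\ln\lambda}$. With high probability $A_k=\emptyset$. Then all neighbors of any node are informed within $\lambda^k$ rounds after that node is. Every node is within $b$ hops of the source, so $b\lambda^k$ rounds suffice.
\end{proof}

\subsection{The \texttt{ReplayPush} Algorithm}
In the \GF{} model, nodes cannot see which neighbors are informed. If the uninformed nodes stay silent, however, the informed ones can keep an exact list.

\begin{quote}\small\sl
\texttt{ReplayPush($r$):}\\
Initially $S=\{r\}$. Nodes outside $S$ place no calls. For $i=1,2,\dots$:
\begin{itemize}
\item[1.] \textit{(Push)} Each node of $S$ with a neighbor outside $S$ calls a uniformly random such neighbor. Every called node answers one caller and joins $S$. Let $M_i$ be the set of these joining calls.
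\item[2.] \textit{(Replay)} Replay $M_i,\dots,M_1$ and then $M_1,\dots,M_i$.
\end{itemize}
\end{quote}

\begin{theorem}\label{thm:small}
For every $f\ge1$, \Rumor{} can be solved in the \GF{} model in $\exp(O(\sqrt{\log n\log b}))$ rounds with high probability.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:replay}, after each iteration every node of $S$ knows $S$ and the messages of its members. So $S$ evolves exactly as in \PPUSH, whichever calls are answered. The first $t$ iterations take $t^2+2t$ rounds, and \Rumor{} is solved once $S=V$. Take $t$ from Theorem~\ref{thm:ppush}(i). Since $L\le b\le n$, we have $t=\exp(O(\sqrt{\log n\log b}))$.

To obtain $r$, let each node volunteer with probability $1/n$ and run $t$ iterations. With probability at least $1/e$ there is exactly one volunteer. Other attempts do no harm, so $O(\log n)$ independent attempts suffice.
\end{proof}

Given $r$, the algorithm needs no knowledge of $n$ or $b$, and it never requires a node to take part in two calls in one round.

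\section{Solving \Rumor{} with Large Fan-In}\label{sec:large}

Theorem~\ref{thm:small} gives the upper bound of Theorem~\ref{thm:main} for $f\le\sqrt n$. In this section $f>\sqrt n$. We use the following result.

\begin{theorem}[Haeupler~\cite{Hae}]\label{thm:hae}
In the \GOSSIP{} model there is a deterministic $O(\log^2n)$-round algorithm that delivers the message of every node to all of its neighbors, on any graph with at most $n$ nodes.
\end{theorem}

Let $\sigma=\lceil6(n/f)\ln n\rceil$, let $k$ be the least integer with
\[
\lambda^{k(k-1)/2}\ge(n/f)(b+1)\sigma,
\]
and let $t=(2b+1)\lambda^k$. Note that $k=O(1+\sqrt{\log(n/f)/\log\lambda})$.

The algorithm grows disjoint \emph{clusters} of awake nodes, one from each seed. Two clusters are adjacent in the \emph{cluster graph} if Step 2b below has placed a call between them. We let $\delta_i(u,v)$ be the distance between the clusters of $u$ and $v$ after step $i$.

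\begin{quote}\small\sl
\texttt{SeededPush:}
\begin{itemize}
\item[1.] Each node becomes a seed with probability $f/(2n)$. The other nodes are asleep and place no calls in Step 2 until they join a cluster.
\item[2.] For $i=1,\dots,t$:
\begin{itemize}
\item[2a.] Each seed draws the picks of Definition~\ref{def:proc} for all members of its cluster and distributes them.
\item[2b.] For each level $j=0,\dots,k$, use one round as follows. For each node picked at level $j$ by a cluster, exactly one of the members that picked it calls it. A sleeping node joins the cluster of one of its first callers.
\item[2c.] Each cluster learns the members of all clusters within distance $\lambda^k$, and their distances.
\end{itemize}
\item[3.] Let $G'$ consist of the edges $\{u,v\}$ of $G$ with $\delta_t(u,v)>\lambda^k$. Repeat $b$ times: run the algorithm of Theorem~\ref{thm:hae} on $G'$, and flood all messages for $\lambda^k$ hops in the cluster graph.
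\end{itemize}
\end{quote}

\begin{theorem}\label{thm:large}
For $f>\sqrt n$, \texttt{SeededPush} solves \Rumor{} in the \GF{} model with high probability, in $\exp(O(\log b+\sqrt{\log(n/f)\log b}))$ rounds.
\end{theorem}

We show that the following hold with high probability.
\begin{itemize}
\item[(a)] Step 2 realizes $t$ steps of an exploration process, and takes $\lambda^{O(k)}$ rounds.
\item[(b)] At most $f$ nodes are incident to edges of $G'$.
\item[(c)] Step 3 solves \Rumor{} in $\lambda^{O(k)}$ rounds.
\end{itemize}
The theorem follows because $\log\lambda=O(\log b)$.

\begin{proof}[Proof of Claim (a)]
By a Chernoff bound, the number of seeds is between $1$ and $f$ with high probability. In a round of Step 2b a node receives at most one call from each cluster, so every call is answered. Thus every picked node is awake after the step, and is in the picker's cluster or an adjacent one. Nodes never change clusters and adjacencies are never lost, so the requirements of Definition~\ref{def:proc} hold.

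Step 2b uses at most $(k+1)t$ rounds in total. By Lemma~\ref{lem:replay}, replaying them backward and forward pools the knowledge inside every cluster. One further replay carries messages across every edge of the cluster graph. So one \LOCAL{} round on the cluster graph costs $O(kt)$ rounds. Step 2c needs $O(\lambda^k)$ such rounds and gives each seed the sets $U_i^j(v)$ of its members. The total is $O(kt^2\lambda^k)=\lambda^{O(k)}$.
\end{proof}

\begin{proof}[Proof of Claim (b)]
For large $n$ we have $\sigma\le n$. Partition $T^*$ into subtrees with between $\sigma$ and $(b+1)\sigma$ nodes each (Lemma~\ref{lem:parts}). A given subtree contains no seed with probability at most $e^{-\sigma f/(2n)}\le n^{-3}$, so with high probability each contains one.

For the analysis, continue the process beyond step $t$, which defines $A_k$. Consider a subtree containing no node of $A_k$. It has a seed and diameter at most $2b$, so all its nodes are awake by step $2b\lambda^k$. Each of its nodes $v$ then has $U_t^k(v)=\emptyset$, and so is isolated in $G'$. By Theorem~\ref{thm:decay}, with high probability the other subtrees contain at most
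\[
|A_k|(b+1)\sigma\le n\lambda^{-k(k-1)/2}(b+1)\sigma\le f
\]
nodes.
\end{proof}

\begin{proof}[Proof of Claim (c)]
An awake node knows its edges in $G'$ from Step 2c, and all edges of a sleeping node are in $G'$. By Claim (b), running Theorem~\ref{thm:hae} on $G'$ overloads no node. Each repetition carries all known messages across the edges of $G'$, and the flooding carries them across all other edges of $G$. The diameter is at most $b$, so $b$ repetitions solve \Rumor. They cost $b\cdot O(\log^2n+kt\lambda^k)=\lambda^{O(k)}$ rounds.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first construct a graph that is slow to explore from a single node. We then embed it in a network in which the other nodes cannot help.

\subsection{Paths Hidden among Decoys}
Fix integers $T\ge16$ and $1\le k\le T-1$. We define graphs $\Gamma_0,\dots,\Gamma_k$, each with an \emph{entry}, an \emph{exit}, and a path between them called its \emph{spine}. The graph $\Gamma_0$ is a single edge.

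For $j\ge1$, the spine of $\Gamma_j$ is a path $x_1,\dots,x_{2T+2}$, with entry $x_1$ and exit $x_{2T+2}$. For each $i\le2T$ we add $T^{j+1}$ new copies of $\Gamma_{j-1}$. We join $x_i$ to the entries of these copies, which we call the \emph{decoys} of $x_i$. We also join the exits of these copies into a clique, the \emph{clique of $x_i$}.

In any copy of $\Gamma_j$ inside $\Gamma_k$, only the entry and exit have neighbors outside the copy. The exit has exactly one neighbor inside it.

\begin{lemma}\label{lem:size}
The number $s_k$ of nodes of $\Gamma_k$ satisfies $T^k\le s_k\le2T^{k(k+7)/2}$. A rumor at the entry can be broadcast in $3kT\log T$ rounds of matchings.
\end{lemma}
\begin{proof}
We have $s_0=2$ and $s_j=2T+2+2T^{j+2}s_{j-1}$. This lies between $Ts_{j-1}$ and $T^{j+3}s_{j-1}$, which gives the size bounds.

Let $c_j$ be the broadcast time of $\Gamma_j$ from its entry, so $c_0=1$. Inform the spine in $2T+1$ rounds. Then, for all $i$ in parallel, let $x_i$ call one decoy and pass the rumor along that copy's spine. Spread it through the clique of $x_i$, and send it back along the spines of all the copies to their entries. Now recurse in each copy. This shows
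\[
c_j\le c_{j-1}+6T+4+\lceil(j+1)\log T\rceil .
\]
Since $j+1\le T$ and $\log T\ge4$, we get $c_k\le3kT\log T$.
\end{proof}

The \emph{exploration game} is played on $\Gamma_k$. The entry is awake at time $0$ and has a fixed identifier. The other identifiers are a uniformly random arrangement of a known set. The player knows $\Gamma_k$. For each awake node, the player sees its position, its identifier, and the set of its neighbors' identifiers.

In each round, every node woken in an earlier round may call one neighbor, specified by identifier, and the callee wakes up. We let the player make the calls of a round one at a time and see each result immediately.

Say that two sleeping nodes are \emph{twins} if they have the same set of awake neighbors. Swapping the identifiers of twins does not change anything the player has seen. Hence, given the history, a call to a sleeping node reaches a uniformly random member of one class of twins.

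\begin{lemma}\label{lem:game}
For every strategy, the exit of $\Gamma_k$ wakes before round $T^k$ with probability at most $T^{-T}$.
\end{lemma}
\begin{proof}
Say that a copy of $\Gamma_j$ is \emph{crossed quickly} if its exit is woken by its neighbor inside the copy, fewer than $T^j$ rounds after its entry woke. We prove by induction on $j$ that this has probability at most $T^{-T}$, conditioned on any history up to the waking of the entry. For $j=0$ it is impossible.

Consider a copy $\Gamma$ of $\Gamma_j$ with $j\ge1$, and put $\theta=T^{j-1}$ and $d=T^{j+1}$. While the exit of $\Gamma$ sleeps, $\Gamma$ can be entered only through its entry, so its spine wakes in order. Call $i\le2T$ \emph{quick} if $x_{i+1}$ wakes fewer than $\theta$ rounds after $x_i$, with the exit of $\Gamma$ still asleep.

Condition on a history up to the waking of $x_i$, in round $r$, in which that exit is asleep. At this moment $x_{i+1}$ and all copies attached to $x_i$ are asleep. In rounds $r+1,\dots,r+\theta-1$, which we call the window, $x_i$ places fewer than $\theta$ calls. If $i$ is quick, then one of two events occurs.

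The first is that some node of the clique of $x_i$ wakes during the window. The first such node is woken from inside its own copy, whose entry $x_i$ woke during the window. That copy is therefore crossed quickly. By induction and a union bound over the calls of $x_i$, this event has probability at most $\theta T^{-T}\le T^{-2}$.

The second is that $x_i$ wakes $x_{i+1}$ during the window, while the clique of $x_i$ and the exit of $\Gamma$ are asleep. At any such moment, $x_i$ is the only awake neighbor of $x_{i+1}$. It is also the only awake neighbor of each decoy that it has not yet called. So $x_{i+1}$ has at least $d-\theta$ twins. This event has probability at most $\theta/(d-\theta)\le2T^{-2}$.

Thus $i$ is quick with conditional probability at most $3T^{-2}$, and whether it is quick is settled by the time $x_{i+1}$ wakes. If $\Gamma$ is crossed quickly, then fewer than $T$ indices take $\theta$ rounds or more, so at least $T$ of the $2T$ indices are quick. The probability of this is at most
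\[
\binom{2T}{T}(3T^{-2})^T\le(12T^{-2})^T\le T^{-T}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppush}(ii)]
Let $T=\lfloor b/(20\log n)\rfloor$, and let $k$ be the largest integer with $2T^{k(k+7)/2}\le n$. Then $k=\sqrt{2\ln n/\ln T}-O(1)$. For large $n$ we have $T\ge16$ and $1\le k\le T-1$. Form $G$ from $\Gamma_k$ by adding $n-s_k$ nodes that form a clique with the entry.

By Lemma~\ref{lem:size}, the entry can broadcast in $L+3kT\log T$ rounds, and any other source can reach the entry in that many rounds. Since $k\log T\le\sqrt2\log n$, we get $b(G)\le b$.

With the entry as source and random identifiers, a push algorithm is a strategy in the exploration game. By Lemma~\ref{lem:game} it needs $T^k$ rounds, except with probability $T^{-T}$. In the stated range, $\ln T$ and $\ln\lambda$ are both $(1+o(1))\ln b$, and $\ln b=o(\sqrt{\ln n\ln b})$. Both assertions follow.
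\end{proof}

\subsection{From the Game to the \GF{} Model}

\begin{theorem}\label{thm:lower}
Let $T\ge16$, $1\le k\le T-1$ and $T^{24k^2}\le n/f$. There is an $n$-node graph $G$ of diameter $2$, with $b(G)\le L+1+3kT\log T$, and a source in $G$ with the following property. Under uniformly random identifiers from $\{1,\dots,n\}$, every \GF{} algorithm spreads the source's rumor in fewer than $T^k$ rounds with probability less than $1/4$.
\end{theorem}

Put $s=s_k$, $\theta=T^k$, $h=10\theta s^2$ and $M=20\theta hf$. The graph $G$ has $M$ disjoint copies of $\Gamma_k$, called \emph{cells}, together with $h$ \emph{hubs} and enough padding nodes to reach $n$. This is possible because $\theta\le s\le2T^{4k^2}$, so that
\[
Ms+h\le210\,s^5f\le T^{24k^2}f\le n.
\]
The hubs, the padding nodes and the entries of the cells form a clique. In addition, each hub is adjacent to every node. A node of a cell other than its entry is called \emph{inner}.

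Any source can call a hub, the clique can be informed in $L$ rounds, and Lemma~\ref{lem:size} then applies to all cells in parallel. This gives the bound on $b(G)$. We take a hub as the source.

We realize the random answering rule by priorities. For each round and each callee, draw a uniformly random order on the identifiers, and let the callee answer its first $f$ callers in this order. Removing unanswered calls from a round then changes nothing else. We index these orders and the algorithm's private random bits by identifiers. Together with the shared random bits, they are independent of the assignment of identifiers to nodes. We consider only the first $\theta-1$ rounds.

Fix a cell $c$. In the \emph{quiet execution} for $c$, the entry of $c$ is awake from the start. An inner node of $c$ wakes when an awake node of $c$ calls it, whether or not the call is answered. Two kinds of calls are \emph{dropped}, meaning that they fail and have no other effect:
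\begin{itemize}
\item calls in either direction between a hub and an inner node of $c$;
\item calls placed by a node of $c$ that is asleep at the start of the round.
\end{itemize}

The \emph{blind sequence} of a node is the sequence of calls it would place if all its calls failed and it answered none. Let $E_c$ be the event that, in the real execution, some call between a hub and an inner node of $c$ is answered. Let $B_c$ be the event that the blind sequence of some inner node of $c$ includes a call to a non-hub. We prove three claims.
\begin{itemize}
\item[(a)] Some cell $c$ has $\Pr[E_c]\le1/10$, and every cell has $\Pr[B_c]\le1/10$.
\item[(b)] If neither $E_c$ nor $B_c$ occurs, the real and quiet executions coincide.
\item[(c)] In the quiet execution, the exit of $c$ learns the rumor with probability at most $T^{-T}$.
\end{itemize}
Together they bound the success probability by $1/5+T^{-T}<1/4$, which proves the theorem.

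\begin{proof}[Proof of Claim (a)]
A hub takes part in at most $f+1\le2f$ answered calls per round. So in every execution $E_c$ occurs for at most $2fh\theta=M/10$ cells, and we can average over $c$.

The blind sequence of an inner node $v$ is determined by its identifier, the set of its neighbors' identifiers, and the random bits. Given these, the identifiers in that set are assigned uniformly to the neighbors of $v$. These neighbors are $h$ hubs and fewer than $s$ other nodes. Each call of the sequence thus goes to a non-hub with probability at most $s/h$. A union bound gives $\Pr[B_c]\le s\cdot\theta\cdot s/h=1/10$.
\end{proof}

\begin{proof}[Proof of Claim (b)]
Suppose the executions agree up to some round, so that the same calls are attempted in it. A sleeping node has answered no call, and all its own calls have failed. It therefore follows its blind sequence and can only call a hub. Hence every dropped call is between a hub and an inner node of $c$. Since $E_c$ does not occur, these calls are unanswered in the real execution. Dropping them changes nothing, and the executions agree for one more round.
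\end{proof}

\begin{proof}[Proof of Claim (c)]
Condition on all random bits and priorities, and on the identifiers of all nodes except the inner nodes of $c$. The remaining identifiers are uniformly arranged on those inner nodes. The initial knowledge of a node outside $c$ does not depend on this arrangement, because it is adjacent to all inner nodes of $c$ or to none.

A player of the exploration game on $c$ can therefore simulate the quiet execution. The player simulates all nodes outside $c$ and all awake nodes of $c$. Calls from awake nodes to nodes of $c$ are the moves of the game. Sleeping nodes affect nobody. When a node wakes, the player sees its identifier and those of its neighbors, and can reconstruct its state, since all its earlier calls failed.

The exit of $c$ cannot learn the rumor without waking. Lemma~\ref{lem:game} now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:polylog}]
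The upper bound follows from Theorems~\ref{thm:small} and~\ref{thm:large}. For the lower bound, set
\[
T=\Big\lfloor\sqrt{\frac{b}{4\log b}}\Big\rfloor,\qquad
k=\Big\lfloor\sqrt{\frac{\log(n/f)}{24\log b}}\Big\rfloor .
\]
Since $b\ge2\log n$ and $n$ is large, we have $T\ge16$ and $k\le T-1$. Also $T^{24k^2}\le n/f$.

If $k\ge1$, apply Theorem~\ref{thm:lower}. Its graph has
\[
b(G)\le L+1+3T^2\log T\le b/2+2+3b/8\le b.
\]
For every algorithm, some assignment of identifiers forces $T^k=\exp(\Omega(\sqrt{\log(n/f)\log b}))$ rounds. In this case $\log(n/f)\ge24\log b$, so the square root dominates the term $\log b$.

If $k=0$, the claimed bound is $b^{\Omega(1)}$. A clique with a pendant path of $\lfloor b/4\rfloor$ nodes has broadcast time at most $b$ and requires $\lfloor b/4\rfloor$ rounds.

For the corollary, let $b$ be polylogarithmic. The bound of Theorem~\ref{thm:main} is then polylogarithmic exactly when $\log(n/f)=O(\log\log n)$. The second statement is the case $b=2\log n$, where $k\ge1$ and the graph has diameter $2$.
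\end{proof}

\section{Discussion}
Unbounded fan-in is essential to the equivalence of \GOSSIP{} and \LOCAL, and Theorem~\ref{thm:main} quantifies what is lost without it. Several questions remain.

First, the theorem leaves the constant in the exponent open. For push algorithms we determined it, but \texttt{ReplayPush} squares the running time, and the hubs enlarge the hard instance polynomially. For the same reason, at $f=n$ our upper bound is only $b^{O(1)}$, and the bound of~\cite{CHKM} is stronger there.

Second, the lower bound uses the fact that unanswered calls go unnoticed. If a node could see the identifiers of all its callers before choosing whom to answer, failed calls would carry information with unbounded fan-in. Our algorithms work in that variant, but our lower bound does not cover it.

Finally, the proof of Theorem~\ref{thm:decay} relies on random picks to keep many busy nodes from calling into the same piece. Randomness is unnecessary when fan-in is unbounded~\cite{Hae}. We do not know whether a deterministic algorithm with fan-in one can achieve $n^{o(1)}$ rounds on all graphs of logarithmic broadcast time.

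\appendix
\section{Two Standard Facts}

\begin{lemma}\label{lem:girth}
A graph on $m\le n$ vertices with no cycle of length at most $2L$ has at most $2m$ edges.
\end{lemma}
\begin{proof}
Otherwise, repeatedly deleting vertices of degree at most $2$ leaves a nonempty subgraph of minimum degree at least $3$. It has no cycle of length at most $2L$, so a ball of radius $L$ in it has at least $1+3(2^L-1)>n$ vertices. This is impossible.
\end{proof}

\begin{lemma}\label{lem:parts}
A tree with maximum degree at most $b$ and at least $\sigma$ nodes can be partitioned into subtrees with between $\sigma$ and $(b+1)\sigma$ nodes each.
\end{lemma}
\begin{proof}
Root the tree. While at least $\sigma$ nodes remain, choose a deepest node whose remaining subtree has at least $\sigma$ nodes, and remove that subtree. It has at most $1+b(\sigma-1)\le b\sigma$ nodes. Fewer than $\sigma$ nodes are left at the end. If any are left, they form a subtree adjacent to the last part removed, and we add them to that part.
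\end{proof}

\end{document}
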